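\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Mean-field Avalanches for Conservative Stochastic Dynamics above Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
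We study the avalanche caused by adding one particle to the stationary state of Activated Random Walk, or of the Stochastic Sandpile, in a large finite subset of $\Z^d$. For every $d\ge5$ and every sleep rate we prove that the critical exponents take their predicted mean-field values. The avalanche contains a given site at distance $r$ with probability of order $r^{2-d}$. Up to logarithmic factors, its radius exceeds $r$ with probability $r^{-2}$ and its size exceeds $n$ with probability $n^{-1/2}$. In particular, avalanches are finite in every infinite volume limit. The proof needs no small parameter. It rests on an exact identity: seen from a typical jump, an avalanche has a spine which is a loop-erased random walk, and the configuration off the spine is the stationary state of the remaining sites.
\end{abstract}
\maketitle

\section{The models and main results}\label{s:intro}

Bak, Tang and Wiesenfeld \cite{BTW} proposed that a system which is fed slowly, and loses mass only at its boundary, drives itself to a critical state. Their evidence for this \emph{self organized criticality} was a power law: the avalanche caused by one extra particle has no typical size. For their deterministic Abelian sandpile, such power laws can be studied through a bijection with spanning trees. No comparable tool has been available for sandpiles with random update rules, which are believed to form a universality class of their own, the \emph{Manna class}. This paper determines the avalanche exponents of two standard members of that class in all dimensions $d\ge5$.

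In \textbf{Activated Random Walk} (ARW), active particles perform independent simple random walks at rate one. An active particle which is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and it stays there until another particle arrives and wakes it. In the \textbf{Stochastic Sandpile model} (SSM), a site with at least two particles sends two of them to independent, uniformly chosen neighbours.

Let $V\subset\Z^d$ be finite, and delete particles when they leave $V$. Adding a particle at a uniformly chosen site and running the dynamics until it stops defines the \emph{driven-dissipative chain}. It has a unique stationary distribution $\pi_V$. Sample a configuration from $\pi_V$, add a particle at the origin, and let $u(y)$ be the number of jumps made from $y$ in the resulting avalanche. The cluster, radius and size of the avalanche are
\[
\Av=\{y:u(y)\ge1\},\qquad \Rad=\max\{|y|:y\in\Av\cup\{0\}\},\qquad S=\sum_y u(y).
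\]
Field theory and simulations place the upper critical dimension of the Manna class at four; see \cite{VDMZ,HP,LW}. Above it, an avalanche should resemble a critical branching random walk. We record the prediction as follows.

\medskip
\textbf{Conjecture.} For $d>4$, stationary avalanches of ARW and SSM have size exponent $\tau=3/2$, meaning that $\P(S\ge n)\approx n^{-1/2}$, and avalanche dimension $D=4$, meaning that the size is cut off at about $L^4$ in a system of diameter $L$.
\medskip

Our main result proves this, together with the exponents for the radius and the two-point function. Write $B_L$ for the Euclidean ball of radius $L$ about the origin in $\Z^d$.

\begin{theorem}\label{main}
Let $d\ge5$, and consider SSM, or ARW with any sleep rate $\lambda\in(0,\infty)$. There is a constant $C$, depending only on $d$ and $\lambda$, such that the following hold for every finite $V\supset B_L$.
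\begin{enumerate}
\item[(i)] For $|y|\le L/2$,
\[ C^{-1}(1+|y|)^{2-d}\le\P(y\in\Av)\le C(1+|y|)^{2-d}.\]
\item[(ii)] For $C\le r\le L/4$,
\[ r^{-2}(\log r)^{-C}\le\P(\Rad>r)\le r^{-2}(\log r)^{C}.\]
\item[(iii)] For $L\ge C$ and $C\le n\le L^4(\log L)^{-C}$,
\[ n^{-1/2}(\log n)^{-C}\le\P(|\Av|\ge n)\le\P(S\ge n)\le n^{-1/2}(\log n)^{C}.\]
\end{enumerate}
\end{theorem}

The next corollary is the form of $D=4$ that is measured in simulations.

\begin{corollary}\label{c:moments}
In the setting of Theorem \ref{main}, let $V=B_L$. For every integer $k\ge1$ we have $\E S^k=L^{4k-2}(\log L)^{O(1)}$ as $L\to\infty$.
\end{corollary}

Since the bounds are uniform in $V$, they pass to infinite volume.

\begin{corollary}\label{c:infinite}
In the setting of Theorem \ref{main}, let $\pi$ be any weak limit of $\pi_{V_m}$ along finite sets $V_m\uparrow\Z^d$. The avalanche caused by adding a particle to a sample of $\pi$ is almost surely finite, and it satisfies (i)--(iii) with $L=\infty$.
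\end{corollary}

\begin{rem}
The dimension cannot be lowered to three. If $y\in\Av$ then $\Rad\ge|y|$, so (i) and (ii) are incompatible for $d\le3$. We prove nothing in the critical dimension $d=4$. We expect the logarithms in (ii) and (iii) to be an artifact of the proof, and we have not optimized their powers.
\end{rem}

\subsection{Background}
Most rigorous work on these models concerns their phase transition at fixed density. Rolla and Sidoravicius \cite{RS} proved that it exists on $\Z$. Basu, Ganguly and Hoffman \cite{BGH} showed that ARW on $\Z$ stays active at arbitrarily low density when $\lambda$ is small, and they remarked that critical behaviour in the Manna class appeared to be out of reach of rigorous methods. The critical density of ARW is now known to be below one in all dimensions and for all $\lambda$ \cite{ST,HRR,AFG}. On $\Z$ it equals the density of the driven-dissipative chain \cite{HJJ,For}. See \cite{LL} for the stationary state of ARW and \cite{LS} for a survey of conjectures.

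Much less is known about avalanches. For ARW on an interval, Hoffman, Johnson, Junge and Meisel \cite{HJJM} proved that the radius has a tail at least of order $1/r$. Johnson, Junge and Meisel \cite{JJM} recently improved this by a factor tending to infinity, for $r$ much larger than the logarithm of the length of the interval. To our knowledge, no avalanche exponent had been determined for either model with symmetric nearest-neighbour jumps on $\Z^d$, in any dimension.

The closest results concern the deterministic Abelian sandpile. Priezzhev \cite{Pri} argued that its upper critical dimension is four, and J\'arai and Redig \cite{JR} proved that its avalanches are finite for $d\ge3$. For $d\ge5$, Bhupatiraju, Hanson and J\'arai \cite{BHJ} and Hutchcroft \cite{Hut} obtained the exponents of Theorem \ref{main}, the latter without logarithmic losses. These works decompose an avalanche into the \emph{waves} of Ivashkevich, Ktitarev and Priezzhev \cite{IKP} and identify waves with pieces of a uniform spanning forest. That identification uses the fact that a site topples at most once in each wave, which fails for ARW and SSM.

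\section{Formal definitions and setup}\label{s:setup}

We treat both models as members of one family of Abelian networks, in the sense of \cite{Dhar99,BL}. Fix $\alpha,\beta\in(0,1]$ and a finite set $U\subset\Z^d$. Each site of $U$ is in state $0$ or $1$, the number of particles resting there. When a particle arrives at a site of $U$, the site is updated at once.
\begin{itemize}
\item A site in state $0$ moves to state $1$ with probability $\alpha$. Otherwise it stays in state $0$ and \emph{releases} one particle.
\item A site in state $1$ moves to state $0$ and releases two particles with probability $\beta$. Otherwise it stays in state $1$ and releases one particle.
\end{itemize}
Released particles \emph{wait} at the site until they \emph{jump}, in order of release, each to an independent uniform neighbour. Particles which land outside $U$ are lost.

SSM is the case $\alpha=\beta=1$. ARW is the case $\alpha=\lambda/(1+\lambda)$, $\beta=1/(1+\lambda)$. To see this, use the site-wise representation of \cite{RS}. There the number of jumps that a site makes before becoming stable depends only on its stack, its initial state and the number of particles it has received, so we may feed it these particles one at a time. If an arrival finds a sleeping particle, one of the two jumps away. In either case a lone active particle remains, and it sleeps with probability $\lambda/(1+\lambda)$ and jumps otherwise. By Lemma \ref{l:lap} below, the two descriptions give the same jump counts and the same final configuration.

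From now on $d\ge5$. The letters $c,C$ denote positive constants that depend only on $d,\alpha,\beta$, and ``large'' means larger than such a constant. We write $B(y,\rho)=y+B_\rho$ and $\ip{f}{g}=\sum_zf(z)g(z)$. Let $X$ be simple random walk, with law $\mathbf P_x$ and transition operator $Q$. Let $G_U$ be its Green's function when killed on leaving $U$, and put $G=G_{\Z^d}$. We recall from \cite{LawLim} that
\begin{equation}\label{e:green}
G(x,y)\asymp(1+|x-y|)^{2-d},\qquad G_{B_L}(0,y)\ge cG(0,y)\quad\text{for }|y|\le L/2 .
\end{equation}
In particular,
\begin{equation}\label{e:harnack}
G(x,v)\le C(1+|v-y|)^{d-2}G(x,y).
\end{equation}
For $\rho\ge1$ put $\omega_{y,\rho}(v)=1+|v-y|/\rho$. Since $2d-\frac92>d$,
\begin{equation}\label{e:conv}
G\big(\omega_{y,\rho}^{\,9/2-2d}\big)(x)\le C\rho^2\,\omega_{y,\rho}(x)^{2-d}.
\end{equation}
This follows by summing separately over $|v-x|\le(|x-y|+\rho)/2$ and over the remaining $v$.

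\subsection{Key ideas and outline of the proofs}
By conservation of mass, the mean of $u$ is a Green's function. This is Dhar's formula \cite{Dhar90}. To go beyond the mean, one needs to know what the configuration looks like in the middle of an avalanche.

We run the avalanche in \emph{nested waves}. The source makes one jump at a time, and between its jumps the rest of the domain is stabilized by the same procedure. At each moment the sites with unfinished work form a self-avoiding path, the \emph{spine}. Lemma \ref{l:spine} computes the occupation measure of this process exactly. The spine is a loop-erased random walk. Given the spine $\gamma$, the configuration off it has law $\pi_{V\setminus\gamma}$, and the spine sites independently carry a spare particle with a fixed probability. Thus the rest of the avalanche starts from a stationary state of a smaller domain, where Dhar's formula applies again.

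For upper bounds on moments, we also need to know how often the spine sites jump later on. We avoid this question by imposing a \emph{cap} on the number of jumps from each site. Induction then bounds all moments of the capped avalanche. In particular, fluctuations of its average over a sphere of radius $\rho$ are smaller than the cap by a factor of about $\rho^{4-d}$. The value at the centre differs from this average by about $\rho^2$. For $d\ge5$, we can therefore choose $\rho$ and the cap to be powers of a logarithm in such a way that the cap is almost never reached.

For the upper bound on the radius, we use the spare particles. An avalanche which travels a distance $r$ has a spine carrying about $r^2$ of them, and these typically cause about $r^4$ further jumps. The mean number of jumps within distance $r$ is of order $r^2$, so such avalanches have probability at most about $r^{-2}$.

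Several ingredients have earlier models. Waves from a single site are due to \cite{IKP}, and a related one-site decomposition for ARW appears in \cite{ST}. Our spine plays the role of the size-biased spine of a branching process \cite{LPP}. The moment bounds are analogues of the tree-graph inequalities of \cite{AN}. Bounding the radius by showing that long clusters are large is a strategy familiar from percolation \cite{KN}.

\subsection{Organization of the paper}
In \S~\ref{s:finite} we collect the consequences of the Abelian property, state three key lemmas, and deduce the main results from them. Nested waves and the spine formula are developed in \S~\ref{s:waves}. The first two key lemmas are proved in \S~\ref{s:cap} and the third in \S~\ref{s:radius}. Open questions are listed in \S~\ref{s:open}.

\section{Finite volume dynamics and the Abelian property}\label{s:finite}

\subsection{Stacks and caps}
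Attach to each site $x$ two independent i.i.d.\ stacks of instructions, independently over sites. The first consists of random maps of $\{0,1\}$, and its $m$th entry is applied to the state at the $m$th arrival. The second consists of uniform neighbours of $x$, called \emph{arrows}, and its $j$th entry is the destination of the $j$th jump. Whenever we run the dynamics by an adapted rule and stop at a stopping time, the unused instructions are independent of the past and have their original law. We then call them \emph{fresh}.

Fix $\sigma\in\{0,1\}^U$ and a finite collection $\xi:\Z^d\to\N$ of added particles. The number $e_x(m)$ of particles released by $x$ in its first $m$ arrivals is nondecreasing in $m$, and it is at most $m+1$. For $f:U\to\N$, extended by zero, let $\inn_f(z)$ be the number of pairs $(x,j)$ such that $j\le f(x)$ and the $j$th arrow of $x$ is $z$. A jump is \emph{legal} if it is made from a site of $U$ with a waiting particle. The \emph{odometer} of a sequence of jumps counts the jumps from each site. Each jump is a new random walk step of one of finitely many particles, so any adapted legal procedure ends after a number of jumps with finite mean.

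A \emph{cap} is a function $\kappa:\Z^d\to\N\cup\{\infty\}$. Call $f$ a \emph{barrier} if
\[
f(z)\ge\min\big\{\kappa(z),\,e_z(\xi(z)+\inn_f(z))\big\}\qquad\text{for all }z\in U.
\]

\begin{lemma}[Least action principle]\label{l:lap}
If the odometer of a legal sequence is at most $\kappa$, then it is at most every barrier. All legal sequences which are maximal subject to the cap have the same odometer $u^\kappa$.
\end{lemma}

\begin{proof}
Consider the first jump which would take the odometer above a barrier $f$, say from $z$. Just before it, the odometer is at most $f$ and equals $f(z)$ at $z$. The jump is legal and respects the cap, so $f(z)<\kappa(z)$ and $f(z)<e_z(\xi(z)+\inn_f(z))$, a contradiction. The second claim follows because the odometer of a maximal sequence is a barrier.
\end{proof}

We write $u=u^\infty$. Then $u^\kappa\le u$, and $u^\kappa=u$ if either of them is strictly below $\kappa$ everywhere. The added particles may be introduced one at a time, in any order.

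\subsection{The stationary state}
Let $A_x$ be the Markov operator on $\{0,1\}^U$ which adds a particle at $x$ and stabilizes. These operators commute by Lemma \ref{l:lap}. The full configuration can be reached from every other one, so their average has a unique stationary law $\pi_U$. By commutation, $\pi_UA_x$ is also stationary for the average. Hence
\begin{equation}\label{e:unique}
\pi_U\text{ is the unique probability measure invariant under every }A_x,\ x\in U.
\end{equation}
Unless stated otherwise, the initial configuration has law $\pi_U$. The final one then has the same law. Taking expectations in the mass balance at each site gives $\E u=\xi+Q\,\E u$ on $U$. This is Dhar's formula,
\begin{equation}\label{e:dhar}
\E u=G_U\xi .
\end{equation}

\subsection{Proof of Theorem \ref{main}}
We now state the three key lemmas. The first bounds the moments of a capped avalanche.

\begin{lemma}\label{l:moments}
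Let $\kappa$ be a finite-valued cap, let $\phi\ge0$ have finite support, and put $g=G\phi$ and $Y=\ip{\phi}{u^\kappa}$. The following hold for all finite $U$ and $\xi$.
\begin{enumerate}
\item[(a)] $\E Y^2\le\ip{\xi}{G_U\phi}^2+2\ip{\xi}{G(\kappa g^2)}$.
\item[(b)] If $(2d+1)\,G(\kappa g^2)\le bg$ pointwise, then for every integer $k\ge1$,
\[ \E Y^k\le k!\,\ip{\xi}{g}\big(\ip{\xi}{g}+k^2b\big)^{k-1}.\]
\end{enumerate}
\end{lemma}

The second says that a slowly growing cap is rarely reached. For $o\in\Z^d$ and $R\ge3$ put
\[
\kappa_{o,R}(v)=\big\lceil\log^{15}(R+|v-o|)\big\rceil .
\]
If $1\le\rho\le R+|y-o|$, then $R+|v-o|\le(R+|y-o|)\,\omega_{y,\rho}(v)$, and so
\begin{equation}\label{e:slow}
\kappa_{o,R}(v)\le C\kappa_{o,R}(y)\,\omega_{y,\rho}(v)^{1/2}.
\end{equation}

\begin{lemma}\label{l:height}
Let $R$ be large and suppose that $\sup G\xi\le(\log R)^{12}$. For every finite $U$ and every $o\in\Z^d$,
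\[
\P\big(u(v)\ge\kappa_{o,R}(v)\text{ for some }v\big)\le G\xi(o)\,e^{-(\log R)^2/2}.
\]
\end{lemma}

The third is the upper bound on the radius.

\begin{lemma}\label{l:radius}
Let $r$ be large and $V\supset B_{4r}$. The avalanche started at the origin satisfies $\P(\Rad>2r)\le r^{-2}(\log r)^{80}$.
\end{lemma}

We postpone the proofs and draw the consequences first. Taking $o=y$ and $\log R=t^{1/15}$ in Lemma \ref{l:height} shows that
\begin{equation}\label{e:tail}
\P(u(y)\ge t)\le G\xi(y)\exp\big(-\tfrac12t^{2/15}\big)\qquad\text{for large integers }t\ge(\sup G\xi)^{5/4}.
\end{equation}
Lemmas \ref{l:moments} and \ref{l:height} also give a variance bound with no cap on the dynamics.

\begin{lemma}\label{l:var}
Let $\kappa=\kappa_{0,r}$ and suppose that $\sup G\xi\le(\log r)^{12}$. Let $\phi:\Z^d\to[0,1]$ be supported in $B_{4r}$. Put $g=G\phi$, $Z=\ip{\phi}{u}$ and $\cB=\{u(v)\ge\kappa(v)\text{ for some }v\}$. For each $k\ge1$ we have $\E[Z^k;\cB]\le1$ once $r$ is large in terms of $k$. For large $r$,
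\[
\Var Z\le1+2\ip{\xi}{G(\kappa g^2)}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:tail}, $\|u(y)\|_{2k}\le C_kr$ for every $y$, so $\|Z\|_{2k}\le C_kr^{d+1}$. By Lemma \ref{l:height}, $\P(\cB)$ decays faster than any power of $r$. The first claim follows from the Cauchy--Schwarz inequality. Off $\cB$ we have $u=u^\kappa$, and $\E Z=\ip{\xi}{G_U\phi}$ by \eqref{e:dhar}. So the second claim follows from Lemma \ref{l:moments}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $U=V$ and $\xi=\delta_0$.

\emph{Part (i).} The upper bound follows from \eqref{e:dhar} and Markov's inequality. For large $K$, \eqref{e:green} and \eqref{e:tail} give
\[
cG(0,y)\le\E u(y)\le K\,\P(y\in\Av)+G(0,y)\sum_{t>K}e^{-t^{2/15}/2}.
\]
Choosing $K$ so that the last sum is below $c/2$ gives the lower bound.

\emph{Upper bounds in (ii) and (iii).} The first is Lemma \ref{l:radius}. For large $n\le(L/4)^4$, take $r=n^{1/4}$. The mean number of jumps from $B_r$ is at most $Cr^2$, so
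\begin{equation}\label{e:sizeup}
\P(S\ge n)\le\P(\Rad>r)+Cr^2/n\le n^{-1/2}(\log n)^{81}.
\end{equation}

\emph{Lower bounds in (ii) and (iii).} Let $r\le L/4$ be large, and apply Lemma \ref{l:var} with $\phi$ the indicator of $B_{2r}\setminus B_r$. Then $g\le Cr^2\omega_{0,r}^{2-d}$. By \eqref{e:green}, \eqref{e:conv} and \eqref{e:slow},
\[
\E Z\asymp r^2,\qquad\E Z^2\le Cr^6(\log r)^{15}.
\]
Hence $\P(\Rad>r)\ge(\E Z)^2/\E Z^2\ge cr^{-2}(\log r)^{-15}$.

Given $n$, choose $r^2=n^{1/2}(\log n)^{97}$. This satisfies $r\le L/4$ in the range of (iii). Off $\cB$ we have $Z\le C(\log r)^{15}|\Av|$. Summing \eqref{e:sizeup}, we get
\[
\E[Z;|\Av|<n]\le1+C(\log r)^{15}\,\E\min(S,n)\le Cn^{1/2}(\log n)^{96}\le\tfrac12\E Z
\]
for large $n$. By Cauchy--Schwarz, $\P(|\Av|\ge n)\ge(\E Z)^2/(4\E Z^2)\ge cr^{-2}(\log r)^{-15}$, which is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:moments}]
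The lower bound follows from (iii) with $n=L^4(\log L)^{-C}$. For the upper bound take $\phi=\1_{B_L}$ and $\kappa=\kappa_{0,L}$. Then $g\asymp L^2\omega_{0,L}^{2-d}$, so Lemma \ref{l:moments}(b) applies with $b=CL^4(\log L)^{15}$. By Lemma \ref{l:var}, the event $\cB$ contributes at most one to $\E S^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:infinite}]
The event $\{\Rad\le r\}$, and the whole avalanche on this event, depend only on the states and stacks in $B_{r+1}$. The avalanche is almost surely finite on this event. So (ii) passes to the limit and implies finiteness. The bounds in (i) and (iii) pass to the limit because, by (ii), their events are approximated by local events uniformly in $m$.
\end{proof}

\section{Nested wave dynamics}\label{s:waves}

\subsection{The order of jumps}
Suppose that a particle has just arrived at $x$. The routine $\cW(x,U)$ is defined by induction on $|U|$.
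\begin{itemize}
\item If $x\notin U$, do nothing.
\item If $x\in U$, repeat the following as long as $x$ has a waiting particle: make one jump from $x$, say to $y$, and run $\cW(y,U\setminus\{x\})$.
\end{itemize}
One repetition is a \emph{wave} from $x$. Particles which return to $x$ during a wave update its state as usual, but the particles they release wait until the wave is over. If no other site of $U$ had a waiting particle at the start, then $\cW(x,U)$ stabilizes $U$.

Let $\cF_t$ be the history just before the $t$th jump, and let $\sigma^t$ be the configuration of states at that moment. The \textbf{spine} $\gamma^t$ lists the sites whose routines are in progress, in the order in which they were started. It is a self-avoiding nearest-neighbour path from $x$ to the site $z_t$ which makes the $t$th jump. All its sites belong to the avalanche cluster, and no site off it has a waiting particle.

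Call a jump \emph{paired} if the particle making it is the first of two released by the same arrival. The \emph{current} jump of $z_t$ is the $t$th jump, and the current jump of any other spine site is its most recent one. Let $\Theta^t$ be the set of spine sites whose current jump is paired. We call these sites \textbf{marked}. The set $\Theta^t$ is $\cF_t$-measurable, and every marked site has a waiting particle. Put
\[
p=\frac{\alpha\beta}{\alpha+\beta}\in(0,\tfrac12],\qquad p_1=p,\qquad p_0=1-p .
\]

\subsection{Waves from a single site}

\begin{lemma}\label{l:wave}
Let $x\in U$ and $U'=U\setminus\{x\}$. Add a particle at $x$ to a sample of $\pi_U$, and let $T_x$ be the number of waves from $x$. Let $\sigma_j$ be the configuration on $U'$ before the $j$th wave. Let $\varepsilon_j=1$ if the $j$th jump from $x$ is paired, and $\varepsilon_j=0$ otherwise. For $\varepsilon\in\{0,1\}$ and $f:\{0,1\}^{U'}\to\mathbb R$,
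\[
\E\sum_{j=1}^{T_x}\1\{\varepsilon_j=\varepsilon\}f(\sigma_j)=G_U(x,x)\,p_\varepsilon\,\pi_{U'}(f).
\]
\end{lemma}

\begin{proof}
Call the left side $\nu_\varepsilon(f)$. Fix $y\in U'$, and let $A_y'$ be the addition operator of the domain $U'$. We first show that $\nu_\varepsilon$ is invariant under $A'_y$.

The label $\varepsilon_j$ depends only on the initial state and the update stack of $x$, so it is defined for all $j\ge1$. Let $\tilde\sigma_j$ be the configuration obtained from the initial one by adding a particle at $y$ and at each of the first $j-1$ arrows of $x$, and stabilizing $U'$ only. Put $F_j=\1\{\varepsilon_j=\varepsilon\}f(\tilde\sigma_j)$. Let $T_y$ and $T_{x+y}$ be the numbers of jumps from $x$ when $\delta_y$ and $\delta_x+\delta_y$ are added in $U$. We run all avalanches by stabilizing $U'$ before each jump from $x$. By Lemma \ref{l:lap}, once the particle at $y$ has been added, the configuration on $U'$ before the $j$th jump from $x$ is $\tilde\sigma_j$. Put $\Lambda=\E\sum_{j\le T_y}F_j$, which is finite.

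Add the particle at $y$ first. When its avalanche ends, the configuration has law $\pi_U$ and the instructions are fresh. Adding the particle at $x$ next, we find that
\[
\E\sum_{j\le T_{x+y}}F_j=\Lambda+\nu_\varepsilon(f).
\]
Now use the opposite order. For the same reason, the terms with $T_x<j\le T_{x+y}$ contribute $\Lambda$. For the other terms, note that $\{j\le T_x\}$, $\varepsilon_j$ and $\sigma_j$ are determined before the $j$th wave of the avalanche from $x$. By Lemma \ref{l:lap}, $\tilde\sigma_j$ is obtained from $\sigma_j$ by adding a particle at $y$ and stabilizing $U'$ with the instructions that are unused at that time. Therefore
\[
\E\sum_{j\le T_{x+y}}F_j=\nu_\varepsilon(A'_yf)+\Lambda .
\]
So $\nu_\varepsilon$ is invariant under every $A_y'$. By \eqref{e:unique}, it is a multiple of $\pi_{U'}$.

It remains to compute the masses. By \eqref{e:dhar}, $\nu_0(1)+\nu_1(1)=G_U(x,x)$. Let $N_s$ be the expected number of arrivals which find $x$ in state $s$. The state of $x$ has the same law at the start and at the end. Thus $N_0+N_1=G_U(x,x)$, and the two kinds of change of state are equally frequent, that is, $\alpha N_0=\beta N_1$. Each change from $1$ to $0$ produces one paired jump, so $\nu_1(1)=\beta N_1=pG_U(x,x)$.
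\end{proof}

\subsection{The spine formula}
For a self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_k)$ in $U$, write $\gamma_*=\gamma_k$ for its endpoint and define
\begin{equation}\label{e:w}
w_U(\gamma)=(2d)^{-k}\prod_{i=0}^kG_{U\setminus\{\gamma_0,\dots,\gamma_{i-1}\}}(\gamma_i,\gamma_i)
=\sum_{n\ge0}\mathbf P_{\gamma_0}\big(X[0,n]\subset U,\ \mathrm{LE}(X[0,n])=\gamma\big).
\end{equation}
Here $\mathrm{LE}$ denotes chronological loop erasure. The second equality is the usual decomposition of a walk at its last visits to $\gamma_0,\gamma_1,\dots$; see \cite{LawLim}. The weights of all paths from $x$ to $z$ sum to $G_U(x,z)$, and $w_U\le w:=w_{\Z^d}$. We also use $\gamma$ for the set of sites of the path.

\begin{lemma}[Spine formula]\label{l:spine}
Add a particle at $x\in U$ to a sample of $\pi_U$ and run $\cW(x,U)$. For every self-avoiding path $\gamma$ in $U$ starting at $x$, every $\Theta\subset\gamma$ and every $f:\{0,1\}^{U\setminus\gamma}\to[0,\infty)$,
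\[
\E\sum_t\1\{\gamma^t=\gamma,\ \Theta^t=\Theta\}\,f\big(\sigma^t|_{U\setminus\gamma}\big)
=w_U(\gamma)\,p^{|\Theta|}(1-p)^{|\gamma|-|\Theta|}\,\pi_{U\setminus\gamma}(f).
\]
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ is Lemma \ref{l:wave}. Let $k\ge1$, and put $U'=U\setminus\{x\}$ and $\gamma'=(\gamma_1,\dots,\gamma_k)$. Let $\Psi(\sigma')$ be the expectation on the left side for $\gamma'$, $\Theta\setminus\{x\}$ and the routine $\cW(\gamma_1,U')$, started from a fixed configuration $\sigma'$.

A jump with spine $\gamma$ can occur only in a wave from $x$ whose arrow is $\gamma_1$. Given the history before the $j$th wave, this arrow has probability $1/(2d)$, and the wave then runs $\cW(\gamma_1,U')$ from $\sigma_j$ with fresh instructions. With $\varepsilon=\1\{x\in\Theta\}$, the left side is therefore
\[
\frac1{2d}\,\E\sum_{j\le T_x}\1\{\varepsilon_j=\varepsilon\}\Psi(\sigma_j)=\frac{G_U(x,x)}{2d}\,p_\varepsilon\,\pi_{U'}(\Psi),
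\]
by Lemma \ref{l:wave}. The induction hypothesis evaluates $\pi_{U'}(\Psi)$.
\end{proof}

\section{Proofs of Lemmas \ref{l:moments} and \ref{l:height}}\label{s:cap}

\subsection{Moments of the capped avalanche}

\begin{proof}[Proof of Lemma \ref{l:moments}]
List the particles of $\xi$ as $x_1,\dots,x_N$. Add them one at a time, and run each avalanche in nested waves \emph{with no cap}. Number all the jumps consecutively, and let $u_t$ be the odometer just before the $t$th jump. Each avalanche starts from $\pi_U$ with fresh instructions, so Lemma \ref{l:spine} applies to each of them.

Put $Y_t=\ip{\phi}{(u^\kappa-u_t)^+}$. This decreases from $Y$ to $0$, and the $t$th jump lowers it by at most $\phi(z_t)$. Telescoping gives
\begin{equation}\label{e:tele}
Y^{k+1}\le(k+1)\sum_t\phi(z_t)\,Y_t^k .
\end{equation}

Suppose that the $t$th jump belongs to the $i$th avalanche and has spine $\gamma$. Let $\xi'$ consist of the particles $x_{i+1},\dots,x_N$, together with one particle at each of the next $\kappa(v)$ unused arrows of every $v\in\gamma$. Add $\xi'$ to the configuration $\sigma^t$ in the domain $U\setminus\gamma$, and let $\tilde u$ be the resulting odometer with cap $\kappa$, computed from the unused instructions. Consider the function equal to $u_t+\kappa$ on $\gamma$ and to $u_t+\tilde u$ on $U\setminus\gamma$. It is a barrier for the original system. Indeed, each site either has value at least $\kappa$, or lies off $\gamma$ and has no waiting particle after all these jumps. By Lemma \ref{l:lap},
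\begin{equation}\label{e:dom}
Y_t\le\sum_{v\in\gamma}\kappa(v)\phi(v)+\tilde Y,\qquad\text{where }\tilde Y=\ip{\phi}{\tilde u}.
\end{equation}
Given $\cF_t$, the law of the right side depends only on $i$, $\gamma$ and $\sigma^t|_{U\setminus\gamma}$. So \eqref{e:tele} and Lemma \ref{l:spine} yield
\begin{equation}\label{e:rec}
\E Y^{k+1}\le(k+1)\sum_{i=1}^N\ \sum_{\gamma:\gamma_0=x_i}w_U(\gamma)\phi(\gamma_*)\;\E_{i,\gamma}\Big(\sum_{v\in\gamma}\kappa(v)\phi(v)+\tilde Y\Big)^k .
\end{equation}
Under $\E_{i,\gamma}$, the configuration on $U\setminus\gamma$ has law $\pi_{U\setminus\gamma}$, and $\xi'$ is independent of it and of the stacks there.

We also need a bound on the spine. Let $\psi\ge0$, and let $G\psi$ denote the operator $f\mapsto G(\psi f)$. A loop erasure is contained in the range of the walk. Hence, by \eqref{e:w} and the Markov property,
\begin{equation}\label{e:kac}
\sum_{\gamma:\gamma_0=x}w_U(\gamma)\phi(\gamma_*)\Big(\sum_{v\in\gamma}\psi(v)\Big)^j
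\le\sum_{n\ge0}\mathbf E_x\Big[\Big(\sum_{s\le n}\psi(X_s)\Big)^j\phi(X_n)\Big]\le j!\,(G\psi)^jg(x).
\end{equation}

\emph{Part (a).} By \eqref{e:dhar} in $U\setminus\gamma$ and the identity $\phi+Qg=g$,
\[
\E_{i,\gamma}\Big(\sum_{v\in\gamma}\kappa(v)\phi(v)+\tilde Y\Big)\le\sum_{i'>i}G_U\phi(x_{i'})+\sum_{v\in\gamma}\kappa(v)g(v).
\]
Insert this in \eqref{e:rec} with $k=1$. The first term contributes $2\sum_{i<i'}G_U\phi(x_i)G_U\phi(x_{i'})\le\ip{\xi}{G_U\phi}^2$. By \eqref{e:kac} with $j=1$, the second contributes at most $2\ip{\xi}{G(\kappa g^2)}$.

\emph{Part (b).} We use induction on $k$, for all $U$ and $\xi$ at once. The case $k=1$ follows from \eqref{e:dhar}. Put $\psi=(2d+1)\kappa g$, so that $G(\psi g)\le bg$. We have $\phi\le g$, and $g(v')\le2d\,g(v)$ for neighbours $v,v'$ because $Qg\le g$. Thus, whatever the arrows are,
\[
\sum_{v\in\gamma}\kappa(v)\phi(v)+\ip{\xi'}{g}\le\ip{\xi}{g}+\sum_{v\in\gamma}\psi(v).
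\]
Put $a=\ip{\xi}{g}+k^2b$. By the induction hypothesis in $U\setminus\gamma$ and Minkowski's inequality, the expectation in \eqref{e:rec} is at most $k!\,(a+\sum_{v\in\gamma}\psi(v))^k$. Expand this power and apply \eqref{e:kac}, whose right side is at most $(kb)^jg(x)$ for $j\le k$. We obtain
\[
\E Y^{k+1}\le(k+1)!\,\ip{\xi}{g}\,(a+kb)^k .
\]
Since $k^2+k\le(k+1)^2$, this completes the induction.
\end{proof}

\subsection{The cap is not reached}

\begin{proof}[Proof of Lemma \ref{l:height}]
Write $\kappa=\kappa_{o,R}$. If $u^\kappa<\kappa$ everywhere then $u=u^\kappa$. Fix $y$ and put $\ell=\log(R+|y-o|)$. We will show that
\begin{equation}\label{e:onesite}
\P\big(u^\kappa(y)=\kappa(y)\big)\le2\,G\xi(y)\,e^{-\ell^2}.
\end{equation}
By \eqref{e:harnack}, the sum of these bounds over $y$ is at most $G\xi(o)e^{-(\log R)^2/2}$ for large $R$, which proves the lemma.

Put $\rho=\ell^7$ and $h=G_{B(y,\rho)}(\cdot,y)$. Let $\phi$ be the exit distribution from $B(y,\rho)$ of the walk started at $y$. Then $(I-Q)h=\delta_y-\phi$, so $g=G\phi=G(\cdot,y)-h$. This function equals $G(\cdot,y)$ outside the ball and is harmonic inside it. Hence
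\begin{equation}\label{e:g}
g\asymp\rho^{2-d}\,\omega_{y,\rho}^{2-d},\qquad\ip{\xi}{g}\le G\xi(y)\le\ell^{12}.
\end{equation}

\emph{A mean value inequality.} Let $Y=\ip{\phi}{u^\kappa}$. Then
\[
u^\kappa(y)-Y=\ip{h}{(I-Q)u^\kappa}=\ip{h}{u^\kappa-\inn_{u^\kappa}}+M,\qquad M:=\ip{h}{\inn_{u^\kappa}-Qu^\kappa}.
\]
Since $e_z(m)\le m+1$, we have $u^\kappa-\inn_{u^\kappa}\le1+\xi$. Also $\ip{h}{1}\le(\rho+1)^2$ and $\ip{h}{\xi}\le\ell^{12}$. As $\kappa(y)\ge\ell^{15}$, for large $R$ we get
\begin{equation}\label{e:mvp}
u^\kappa(y)<Y+M+\kappa(y)/3 .
\end{equation}

\emph{The spherical average.} By \eqref{e:conv}, \eqref{e:slow} and \eqref{e:g},
\[
G(\kappa g^2)\le C\kappa(y)\rho^{6-2d}\,\omega_{y,\rho}^{2-d}\le C\kappa(y)\rho^{4-d}g .
\]
Since $d\ge5$, Lemma \ref{l:moments}(b) applies with $b=C\kappa(y)\ell^{-7}$. Take $k=\lceil\ell^2\rceil$. Then $k(\ip{\xi}{g}+k^2b)\le C\kappa(y)/\ell$. By Markov's inequality, for large $R$,
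\begin{equation}\label{e:Ytail}
\P\big(Y\ge\kappa(y)/3\big)\le\ip{\xi}{g}\,\frac{3k}{\kappa(y)}\Big(\frac C\ell\Big)^{k-1}\le G\xi(y)\,e^{-\ell^2}.
\end{equation}

\emph{The noise.} Run the capped process in a fixed adapted order. Then $M$ is the final value of a martingale, to which a jump from $v$ to $v'$ contributes $h(v')-Qh(v)$. This increment is at most $CG(v,y)$ in absolute value, and it vanishes unless $v\in B(y,\rho+1)$. The squares of these bounds sum to at most
\[
C\sum_{v\in B(y,\rho+1)}\kappa(v)G(v,y)^2\le C\kappa(y).
\]
By \eqref{e:harnack} and \eqref{e:dhar}, the probability that any jump is made from $B(y,\rho+1)$ is at most $C\rho^{2d}G\xi(y)$. Apply the Azuma--Hoeffding inequality conditionally on the history before the first such jump. This gives
\begin{equation}\label{e:Mtail}
\P\big(M\ge\kappa(y)/3\big)\le C\rho^{2d}G\xi(y)\,e^{-c\kappa(y)}\le G\xi(y)\,e^{-\ell^2}.
\end{equation}
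Together, \eqref{e:mvp}, \eqref{e:Ytail} and \eqref{e:Mtail} prove \eqref{e:onesite}.
\end{proof}

\section{Proof of Lemma \ref{l:radius}}\label{s:radius}

Throughout this section $r$ is large, $V\supset B_{4r}$, and
\[
\ell=\log r,\qquad J=\lceil10\ell\rceil,\qquad\delta=r/J .
\]
We first show that a typical spine has the geometry of a random walk path. We then show that the spare particles on such a spine cause many jumps. A pigeonhole argument finishes the proof.

\subsection{Geometry of the spine}

\begin{definition}
Let $\gamma$ be a self-avoiding path from $0$ to a site $z$ with $r\le|z|\le3r$. We call $\gamma$ \textbf{regular} if the following hold.
\begin{enumerate}
\item[(R1)] For all $v\in\Z^d$ and $1\le s\le t$, the set $\gamma\cap B(v,t)$ can be covered by at most $\ell^5(t/s)^2$ balls of radius $s$.
\item[(R2)] $|\gamma\cap B(z,\delta/2)|\ge r^2\ell^{-5}$.
\end{enumerate}
\end{definition}

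We use one result on loop-erased walk, due to Barlow and J\'arai \cite[Proposition 3.11 in the arXiv version]{BJ}. Let $d\ge5$ and $[-4N,4N]^d\subset D\subset\Z^d$. Consider the loop erasure of a walk from $0$ stopped on leaving $D$, and let $M_N$ be its number of steps before it first hits the inner boundary of $[-N,N]^d$. Then
\begin{equation}\label{e:BJ}
\mathbf P_0(M_N<\theta N^2)\le Ce^{-c/\theta}\qquad\text{for all }\theta>0 .
\end{equation}
The constants depend only on $d$, so the bound also holds for the infinite loop-erased walk.

\begin{lemma}\label{l:regular}
The paths from $0$ to $\{r\le|z|\le3r\}$ which are not regular have total $w$-weight at most $Cr^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{e:w}, the paths which leave $B_{r^3}$ have weight at most $Cr^d\,r^{3(2-d)}\le Cr^{-4}$. We discard them.

\emph{Condition (R1).} Let $E$ be the event that the walk $X$ from $0$ has the following two properties.
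\begin{itemize}
\item For all $v\in B_{r^3}$ and integers $1\le t\le5r^3$, it spends at most $\ell^2t^2$ steps in $B(v,t)$.
\item Whenever $X_n\in B_{r^3}$ and $m\le r^6$, we have $|X_{n+m}-X_n|\le\ell\sqrt m$.
\end{itemize}
The time spent in $B(v,t)$ has an exponential tail on the scale $t^2$, and increments have Gaussian tails. A union bound gives $\mathbf P_0(E^c)\le r^Ce^{-c\ell^2}$.

On $E$, every subset $\gamma$ of the range of $X$ in $B_{r^3}$ satisfies (R1). Indeed, a nonempty set $\gamma\cap B(v,t)$ lies in $B(v',t')$ for some $v'\in\gamma$ and $t'=\min(2t,2r^3)$. If $s\ge t'$, one ball suffices. Otherwise choose a maximal subset of $\gamma\cap B(v',t')$ with mutual distances greater than $s$. The balls of radius $s$ around its points cover. The balls of radius $s/2$ are disjoint and lie in $B(v',2t')$, and the walk spends at least $s^2/(4\ell^2)$ steps in each. So there are at most $C\ell^4(t/s)^2$ points.

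The time spent by $X$ in $B_{3r}$ has second moment at most $Cr^4$. By \eqref{e:w} and Cauchy--Schwarz, the remaining paths which violate (R1) have weight at most $r^Ce^{-c\ell^2}$.

\emph{Condition (R2).} Put $N=\lfloor\delta/(8\sqrt d)\rfloor$. Let $z'$ be the first point of $\gamma$ in $B(z,\delta/4)$. The cube $z'+[-N,N]^d$ lies in $B(z,\delta/2)$ and does not contain $z$. Let $\eta$ be the segment of $\gamma$ from $z'$ to its next visit to the inner boundary of this cube. If (R2) fails, then $\eta$ has fewer than $N^2/\ell^2$ steps.

Green's functions increase with the domain and are at least one on the diagonal. So by \eqref{e:w}, $w(\gamma)$ is at most the product of the weights of $\eta$ and of the segments before and after it. The infinite loop-erased walk from $z'$ begins with $\eta$ with probability
\[
w(\eta)\,\mathbf P_{\eta_*}(X_n\notin\eta\text{ for all }n\ge1)\ge c\,w(\eta)/N ,
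\]
where we used the gambler's ruin estimate for escaping from a face of the cube. By \eqref{e:BJ}, the short segments $\eta$ from $z'$ have total weight at most $CNe^{-c\ell^2}$. Summing over $z$, $z'$ and the other two segments gives at most $r^Ce^{-c\ell^2}$.
\end{proof}

\subsection{Jumps caused by the spare particles}
Fix a regular path $\gamma$ in $V$ with endpoint $z$. Put $U=V\setminus\gamma$ and $\Gamma=\gamma\cap B(z,3\delta/4)$. Mark each site of $\Gamma$ independently with probability $p$, and let each marked site send one particle to a uniform neighbour. Call the resulting collection $\xi$. Add $\xi$ to an independent sample of $\pi_U$, stabilize $U$, and let $Z_\gamma$ be the number of jumps made from $B(z,\delta)$.

\begin{lemma}\label{l:bushes}
For every $n\ge r^2\ell^{-5}/4$ we have $\P(Z_\gamma\le4n)\le\ell^{77}n/r^4$.
\end{lemma}

\begin{proof}
We may assume that $n\le r^4\ell^{-17}$. Define $s$ by $s^2=10n\ell^{14}/r^2$, so that $2\le s\le\delta/4$. For $t\ge1$ let $N_t=\bigcup_{v\in\Gamma}B(v,t)$. Put $\phi=\1_{N_s}$ and $Z=\ip{\phi}{u}$. Since $N_s\subset B(z,\delta)\subset B_{4r}$, we have $Z\le Z_\gamma$. We will apply Chebyshev's inequality to $Z$, conditionally on $\xi$.

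By (R1), $|\gamma\cap B(x,t)|\le C\ell^5t^2$ for all $x$ and $t\ge1$. Summing over dyadic shells gives
\begin{equation}\label{e:pot}
\sum_{v\in\gamma:\,|v-x|\ge\rho}G(x,v)\le C\ell^5(1+\rho)^{4-d}\qquad(x\in\Z^d,\ \rho\ge0).
\end{equation}
In particular $\sup G\xi\le C\ell^5$, so Lemma \ref{l:var} applies. Also $|\xi|\le|\Gamma|\le C\ell^3r^2$.

\emph{The mean.} For $v\in\gamma$ let $\mathrm{Es}(v)=\mathbf P_v(X_i\notin\gamma\text{ for all }i\ge1)$. By a last exit decomposition, $\sum_{v\in\gamma}G(x,v)\mathrm{Es}(v)=1$ for every $x\in\gamma$. By \eqref{e:pot}, the sites with $|v-x|\ge\ell^6$ contribute at most $1/2$. If $x\in\gamma\cap B(z,\delta/2)$, all the other sites of $\gamma$ lie in $\Gamma$. Summing over such $x$, and using (R2) and \eqref{e:pot}, we get
\[
\tfrac12r^2\ell^{-5}\le\sum_{v\in\Gamma}\mathrm{Es}(v)\sum_{x\in\gamma}G(x,v)\le C\ell^5\sum_{v\in\Gamma}\mathrm{Es}(v).
\]
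Let $a(y)=\mathbf P_y(X_i\notin\gamma\text{ for all }i\ge0)$. Then $\ip{\xi}{a}$ is a sum of independent $[0,1]$-valued variables, and its mean is $p\sum_{v\in\Gamma}\mathrm{Es}(v)\ge cr^2\ell^{-10}$. By Chernoff's bound, with probability at least $1-e^{-r}$,
\begin{equation}\label{e:escape}
\ip{\xi}{a}\ge r^2\ell^{-11}.
\end{equation}
Fix $\xi$ satisfying \eqref{e:escape}. A walk from a neighbour $y$ of $\Gamma$ stays in $N_s$ up to time $s^2/\ell^2$, except with probability $Ce^{-c\ell^2}$. Hence $G_U\phi(y)\ge s^2\ell^{-2}(a(y)-Ce^{-c\ell^2})$, and
\begin{equation}\label{e:mean}
\E[Z\mid\xi]=\ip{\xi}{G_U\phi}\ge s^2r^2\ell^{-14}=10n .
\end{equation}

\emph{The variance.} Let $\kappa=\kappa_{0,r}$, $g=G\phi$ and $D(x)=\mathrm{dist}(x,\Gamma)$. By (R1), $|N_t\cap B(x,t')|\le C\ell^5(t')^2t^{d-2}$ for $t'\ge t\ge1$. Summing over dyadic shells gives
\begin{equation}\label{e:sausage}
G\1_{N_t}(x)\le C\ell^5t^{d-2}(t+D(x))^{4-d}\le C\ell^5t^2 .
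\end{equation}
Since $d\ge5$, this implies $g^2\le C\ell^{10}s^6(s+D)^{-2}$. On $B_{8r}$ we have $\kappa\le C\ell^{15}$ and $D\le12r$, so there
\[
\kappa g^2\le C\ell^{25}s^6\sum_tt^{-2}\1_{N_t},
\]
where $t$ runs over the $O(\ell)$ values $s,2s,4s,\dots$ up to $24r$. By \eqref{e:sausage}, $G(\kappa g^2\1_{B_{8r}})\le C\ell^{31}s^6$.

Outside $B_{8r}$ we have $g(v)\le C|N_s|\,|v|^{2-d}\le C\ell^5r^2s^{d-2}|v|^{2-d}$. So \eqref{e:conv} and \eqref{e:slow} give
\[
G(\kappa g^2\1_{B_{8r}^c})\le C\ell^{25}s^{2d-4}r^{10-2d}\le C\ell^{25}s^6 .
\]
By Lemma \ref{l:var}, $\Var(Z\mid\xi)\le C\ell^{34}r^2s^6$. Together with \eqref{e:mean}, this yields
\[
\P(Z\le4n\mid\xi)\le\frac{C\ell^{34}r^2s^6}{s^4r^4\ell^{-28}}=\frac{C\ell^{62}s^2}{r^2}\le\frac{C\ell^{76}n}{r^4}.
\]
Adding the probability $e^{-r}$ that \eqref{e:escape} fails completes the proof.
\end{proof}

\subsection{Completing the proof}
Consider the avalanche from the origin in $V$. For $1\le j\le J$, let $T_j$ be the number of jumps made from the annulus
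\[
H_j=\big\{z:\big||z|-2r\big|\le j\delta\big\}.
\]
These annuli increase to $H_J=\{r\le|z|\le3r\}$, and $\E T_J\le Cr^2$. We claim that for $j<J$ and $n\ge1$,
\begin{equation}\label{e:palm}
\E[T_j;\,T_{j+1}\le4n]\le C\ell^{77}n/r^2 .
\end{equation}
Run the avalanche in nested waves. The left side equals
\[
\E\sum_t\1\{z_t\in H_j\}\,\P(T_{j+1}\le4n\mid\cF_t).
\]
By Lemmas \ref{l:spine} and \ref{l:regular}, the jumps whose spine is not regular contribute at most $Cr^{-4}$.

Suppose that $\gamma^t=\gamma$ is regular and ends at $z\in H_j$. Then $B(z,\delta)\subset H_{j+1}$. Every site of $\gamma$ jumps at least once, so $T_{j+1}\ge r^2\ell^{-5}$ by (R2). Such jumps therefore contribute nothing if $4n<r^2\ell^{-5}$.

Otherwise, continue from time $t$ as follows. Make one jump from each marked site of $\Gamma$, and then stabilize $V\setminus\gamma$. These jumps are legal. By Lemma \ref{l:lap}, $T_{j+1}$ is at least the number of jumps made from $B(z,\delta)$ in the stabilization of $V\setminus\gamma$. Given $\cF_t$, the law of this number depends only on $\gamma$, $\Theta^t$ and $\sigma^t|_{V\setminus\gamma}$. By Lemma \ref{l:spine}, the jumps with spine $\gamma$ thus contribute at most $w_V(\gamma)\,\P(Z_\gamma\le4n)$. The paths ending in $H_j$ have total weight at most $Cr^2$, so Lemma \ref{l:bushes} proves \eqref{e:palm}.

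The avalanche cluster is connected. Hence $\Rad>2r$ implies $T_1\ge1$. By Markov's inequality, $\P(T_J>r^4)\le Cr^{-2}$. Suppose that $T_1\ge1$ and $T_J\le r^4$. Since $2^{J-1}>r^4$, there is $j<J$ with $T_{j+1}\le2T_j$. Choosing a power of two $n$ with $n\le T_j<2n$, we have $n\le r^4$ and $T_{j+1}\le4n$. There are at most $C\ell^2$ possible pairs $(j,n)$. By \eqref{e:palm},
\[
\P(\Rad>2r)\le Cr^{-2}+\sum_{(j,n)}\frac1n\,\E[T_j;\,T_{j+1}\le4n]\le C\ell^{79}r^{-2}.
\]
For large $r$ this is at most $\ell^{80}r^{-2}$, which proves Lemma \ref{l:radius}. \qed

\section{Concluding remarks and open questions}\label{s:open}
Above four dimensions, ARW at every sleep rate and SSM have the same avalanche exponents as the deterministic sandpile. The proof leaves several questions open.
\begin{enumerate}
\item \textbf{Sharp asymptotics.} Do (ii) and (iii) of Theorem \ref{main} hold up to constant factors? Does a large avalanche converge to super-Brownian motion after rescaling? Both would seem to require replacing the cap in \eqref{e:dom} by the true number of later jumps from each spine site.
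\item \textbf{Four and fewer dimensions.} Lemmas \ref{l:wave} and \ref{l:spine} hold in every dimension, but the gain $\rho^{4-d}$ in \S~\ref{s:cap} disappears for $d\le4$. In $d=4$ one expects the same exponents with logarithmic corrections. In $d\le3$ the exponents are expected to be new, and finding them remains the central problem for the Manna class.
\item \textbf{Uniqueness of the critical state.} Corollary \ref{c:infinite} applies to every limit point of $\pi_V$. We do not prove that there is only one, which Levine and Silvestri \cite{LS} conjecture for ARW.
\end{enumerate}

\end{document}
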